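\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
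\newcommand{\calX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}

\title[Poisson summation and lattice energy]{A converse to Poisson summation and sharp linear programming bounds for lattice energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linear programming bounds for the energy of lattices in $\R^n$ whose auxiliary functions depend on $k$ vectors, using real Fourier analysis together with the $p$-adic functional equation of Godement--Jacquet. There are two main results, both for $k\geq 2n+1$: 1. we characterize the $k$-th moment measures of uniformly discrete random unimodular lattices by positivity, positive definiteness, two normalizations and a support condition; 2. we show that the bound of order $k$ equals the minimal lattice energy in every dimension $n$, for a class of potentials containing all Gaussians and all summable inverse power laws.
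\end{abstract}

\maketitle

\section{Introduction and main results}

Poisson summation turns a single function with suitable signs into an inequality valid for all lattices. For example, it gives the sphere packing bound of Cohn--Elkies \cite{CE}, through which Viazovska \cite{Via} proved that $E_8$ is optimal. It is natural to ask which true inequalities can be reached in this way.

We consider this question for energy. Let $n\geq2$, and let $\calL$ be the space of \textit{unimodular} lattices in $\R^n$, that is, lattices of covolume one. For an even continuous potential $u:\R^n\smallsetminus\{0\}\to[0,\infty)$, put
\[
 E_u(\Lambda)=\sum_{x\in\Lambda\smallsetminus\{0\}}u(x),\qquad \Lambda\in\calL .
\]
For Gaussians and inverse power laws, minimizing $E_u$ is the classical problem on minima of theta functions and Epstein zeta functions. We refer to Sarnak--Str\"ombergsson \cite{SS}, and to Luo--Wei \cite{LW3,LW4} for recent work in dimensions $3$ and $4$ by direct estimates. Our problem is the following.

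\begin{Que}\label{Q:main}
Is there a linear programming bound, based only on Poisson summation, whose value is $\min_{\calL}E_u$ in every dimension and for general potentials $u$?
\end{Que}

Two lines of earlier work bear on this question.

\subsection{Energy bounds \`a la Cohn--Kumar}

The basic bound is due to Cohn--Kumar \cite[Sect. 9]{CK}. Its sharpness in dimensions $8$ and $24$ was proved by Cohn--Kumar--Miller--Radchenko--Viazovska \cite{CKMRV}.

\begin{Thm}
Let $f$ be a real Schwartz function on $\R^n$ with $f\leq u$ away from $0$ and $\wh f\geq0$. Then $E_u(\Lambda)\geq \wh f(0)-f(0)$ for all $\Lambda\in\calL$. If $u$ is a Gaussian and $\Lambda$ is $E_8$ or the Leech lattice, then equality holds for some $f$.
\end{Thm}

For recent progress in the plane, see \cite{FP} and the references there. The same inequality holds for every periodic configuration of density one, and for this reason it cannot answer Question \ref{Q:main}. Indeed, take $u=u_0+Mu_1$, where $u_0$ is supported in the unit ball, and $u_1$ is supported in $1<|x|<3\sqrt n$ and equals $1$ for $\sqrt n\leq|x|\leq2\sqrt n$. By Minkowski's theorem every unimodular lattice has energy at least $2M$. A periodic configuration of distant clusters of diameter less than $1$ has energy independent of $M$.

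\subsection{Higher order bounds \`a la Coregliano--Jeronimo--Jones}

To make use of the group structure, one can apply Poisson summation to $k$-tuples. For linear codes this was done by Coregliano--Jeronimo--Jones \cite{CJJ1} and by Loyfer--Linial \cite{LL}. The resulting programs are exact \cite[Thm. 1.2]{CJJ2}.

\begin{Thm}
Let $k\geq n$. Consider the functions $a\geq0$ on $(\mathbb F_q^n)^k$ with $\wh a\geq 0$ and $a(0)=1$ which are supported on tuples spanning a code of minimum distance at least $d$. The maximum of $\sum_xa(x)$ is the $k$-th power of the largest size of a linear code in $\mathbb F_q^n$ of minimum distance at least $d$.
\end{Thm}

The proof averages $a$ over the finite group $\GL_k(\mathbb F_q)$ and applies M\"obius inversion over subspaces. It also shows that the invariant optimal solutions are convex combinations of actual codes. A dual proof appears in \cite{CJJLL}, where lattices are named as a further direction. In Euclidean space, Cohn--de Laat--Salmon \cite{CLS} introduced a packing bound for lattices with $k=2$. For finitely many particles in a compact space, de Laat \cite{dL} constructed a convergent semidefinite hierarchy for energy. To our knowledge, no exactness or convergence theorem was available for linear programming bounds on lattice energy with general potentials.

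The argument for codes does not transfer directly. The symmetry group becomes $\GL_k(\Z)$, which is not amenable, so one cannot average over it.

\subsection{Main result I: a converse to Poisson summation}

Let $M_{n,k}$ be the space of real $n\times k$ matrices, viewed as $k$-tuples of vectors in $\R^n$. Fix $\delta>0$. Let $\calL_\delta\subset\calL$ be the set of lattices with no non-zero vector shorter than $\delta$; it is compact by Mahler's criterion. Let $\calX_\delta$ be the set of $X\in M_{n,k}$ such that:
\begin{itemize}
\item every $n\times n$ minor of $X$ is an integer;
\item $|Xz|\in\{0\}\cup[\delta,\infty)$ for every $z\in\Z^k$.
\end{itemize}
This set is closed and stable under $\GL_k(\Z)$, and it contains $\Lambda^k$ for each $\Lambda\in\calL_\delta$. We call a positive tempered measure $\mu$ on $M_{n,k}$ \textit{admissible} if it is supported on $\calX_\delta$ and $\wh\mu$ is a positive measure.

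A probability measure $P$ on $\calL$ has a $k$-th \textit{moment measure} $\mu_P$, defined by
\[
 \int F\,d\mu_P=\int_{\calL}\sum_{X\in\Lambda^k}F(X)\,dP(\Lambda).
\]
For the Haar measure these are the mean values studied by Rogers \cite{Rog}. If $P$ is carried by $\calL_\delta$, then Poisson summation shows that $\mu_P$ is admissible and that $\mu_P(\{0\})=\wh{\mu_P}(\{0\})=1$. Our first result is the converse.

\begin{Thm}\label{T:Main-1}
Suppose that $k\geq2n+1$, and let $\mu$ be an admissible measure.
\begin{enumerate}
\item We have $\wh\mu(\{0\})\leq\mu(\{0\})$.
\item If $\wh\mu(\{0\})=\mu(\{0\})=1$, then $\mu=\mu_P$ for a unique probability measure $P$ on $\calL_\delta$.
\end{enumerate}
\end{Thm}

In (2), invariance of $\mu$ under $\GL_k(\Z)$ is part of the conclusion. Unlike in the characterization of Dirac combs by Lev--Olevskii \cite{LO}, the support of $\mu$ need not be discrete, and nothing is assumed about the support of $\wh\mu$.

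The proof has three steps. First we average $\mu$ over an abelian group of shears, which leaves its restriction to a large subspace unchanged. Next we attach to the averaged measure a limit measure, which records the lattices spanned by large matrices distributed according to $\wh\mu$. We determine this limit by testing it against adelic functions whose Fourier transforms are constant on matrices with integral minors; the Godement--Jacquet functional equation supplies enough of them. Finally we recover $\mu$ from the limit by positivity and a unique continuation argument.

\subsection{Main result II: sharp bounds in every dimension}

Let $\calP$ be the cone of real functions $f\in C_c^\infty(M_{n,k})$ with $\wh f\geq0$. For a function $\Psi$ on $\calX_\delta\smallsetminus\{0\}$, we define the bound of \textit{order $k$} by
\[
 \LP_k(\Psi)=\sup\big\{\wh f(0)-f(0)\ \big|\ f\in\calP,\ f\leq\Psi\text{ on }\calX_\delta\smallsetminus\{0\}\big\}.
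\]

\begin{Thm}\label{T:Main-2}
Suppose that $k\geq2n+1$ and $\calL_\delta\neq\emptyset$. For every even lower semicontinuous function $\Psi:\calX_\delta\smallsetminus\{0\}\to[0,\infty]$, we have
\[
 \LP_k(\Psi)=\min_{\Lambda\in\calL_\delta}\ \sum_{X\in\Lambda^k\smallsetminus\{0\}}\Psi(X).
\]
\end{Thm}

Placing the objective on the first column, as Loyfer--Linial do for codes, we obtain an answer to Question \ref{Q:main}.

\begin{Cor}\label{C:energy}
Suppose that $u(x)\geq u_*>0$ for $0<|x|\leq r$, and that some unimodular lattice has energy at most $E<\infty$. Let $0<\delta\leq 2u_*r/(2u_*+E)$ and $k\geq2n+1$. Then
\[
 \min_{\Lambda\in\calL}E_u(\Lambda)=\sup_f\big(\wh f(0)-f(0)\big),
\]
where $f$ runs over the functions in $\calP$ such that $f(x,0,\dots,0)\leq u(x)$ for $|x|\geq\delta$, and $f\leq0$ at all other non-zero points of $\calX_\delta$.
\end{Cor}

\begin{proof}
A lattice with a non-zero vector of length $t$ has energy at least $2u_*\lfloor r/t\rfloor$. Hence every unimodular lattice of energy at most $E$ lies in $\calL_\delta$. The matrices $(x,0,\dots,0)$ form an open and closed subset of $\calX_\delta$. Apply Theorem \ref{T:Main-2} with $\Psi=u(x)$ on this subset and $\Psi=0$ elsewhere.
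\end{proof}

The corollary covers all Gaussians and all potentials $|x|^{-s}$ with $s>n$, at an order which does not depend on the potential.

\begin{Rmk}
Theorem \ref{T:Main-2} also computes the minimum on $\calL_\delta$ of any continuous $F\geq0$, such as the covering radius or the quantization error. Choose an even $\Psi_0\geq0$ in $C_c(\calX_\delta)$, supported on matrices spanning a unimodular lattice, whose sum $s(\Lambda)$ over $\Lambda^k$ is positive on $\calL_\delta$. Then take $\Psi(X)=\Psi_0(X)\,(F/s)(X\Z^k)$.
\end{Rmk}

\subsection{Speculations: the optimal order}

Theorem \ref{T:Main-1}(2) fails for $2\leq k\leq n$. Indeed, the counting measure of the lattice $M_{n,k}(\Z)\cdot\operatorname{diag}(2,\frac12,1,\dots,1)$ is admissible for $\delta=\frac12$, and both of its atoms at $0$ equal $1$. It is not invariant under permutations of the columns, so it is not a moment measure.

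\begin{Que}
Does Theorem \ref{T:Main-1} hold for some $k$ with $n+1\leq k\leq2n$? Is the supremum in Corollary \ref{C:energy} attained if Schwartz functions are allowed?
\end{Que}

We do not settle these questions. Our auxiliary functions come from duality and are not explicit, and we do not identify the minimizing lattices.

\subsection*{Organization of the paper}

Section \ref{S:back} collects standard facts. Section \ref{S:test} constructs the test functions at the finite places, and Section \ref{S:shear} applies them to measures invariant under shears. Theorems \ref{T:Main-1} and \ref{T:Main-2} are proved in Sections \ref{S:I} and \ref{S:II}.

\subsection*{Notations and conventions}

\begin{itemize}
\item From now on $k\geq2n+1$ and $m=k-n$, so that $m\geq n+1$.
\item We put $\la X,Y\ra=\operatorname{tr}(X^tY)$, $e(t)=e^{2\pi it}$ and $\wh f(Y)=\int f(X)e(-\la X,Y\ra)\,dX$. The inverse transform is $\check f$.
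\item The group generated by the columns of $X$ is $\spn X$; over $\Q_p$ we take the $\Z_p$-module. A lattice $L\subset\R^n$ has covolume $|L|$, dual $L^*$ and completion $\wh L=L\otimes\wh\Z$.
\item If $X\in\calX_\delta$ has rank $n$, then $\spn X$ is a lattice by Cramer's rule. Its covolume is the greatest common divisor of the minors, hence an integer.
\item A \textit{window} on a real vector space $V$ is a function $w\geq0$ in $C_c^\infty(V)$ of integral $1$. We set $w_R(x)=R^{-\dim V}w(x/R)$.
\item On a $p$-adic space, $\calS$ denotes the locally constant functions of compact support.
\end{itemize}

\section{Some backgrounds}\label{S:back}

\subsection{Positive definite measures and marginals}

A measure is \textit{translation bounded} if its total variation on unit balls is uniformly bounded. We call $\mu$ \textit{tame} if $\mu$ and $\wh\mu$ are both translation bounded measures.

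\begin{Lem}\label{L:tame}
\begin{enumerate}
\item An admissible measure $\mu$ is even and tame, with bounds depending only on $n,k,\delta$ and $\mu(\{0\})$.
\item A tempered distribution which vanishes near $0$, and whose Fourier transform is a positive measure, is zero.
\end{enumerate}
\end{Lem}

\begin{proof}
In (1), $\mu$ is even because $\mu$ and $\wh\mu$ are real. Choose a smooth $\theta\geq0$ supported in the open ball of radius $\delta$, with $\wh\theta\geq0$ and $\theta(0)=1$. For every $Z$ we have
\[
 \int\wh\theta(Y-Z)\,d\wh\mu(Y)=\mu(\{0\}),\qquad
 \int\theta(X-Z)\,d\mu(X)\leq\int\wh\theta\,d\wh\mu=\mu(\{0\}).
\]
Since $\theta$ and $\wh\theta$ are positive near $0$, this proves (1). In (2), the first integral vanishes for all $Z$ once the support of $\theta$ is small enough.
\end{proof}

\begin{Lem}\label{L:marginal}
Let $\mu$ be a tame measure on $V_1\times V_2$, let $w$ be a window on $V_2$, and let $\varphi$ be a Schwartz function on $V_1$. In dual coordinates $(y_1,y_2)$ we have
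\[
 \lim_{R\to\infty}\int\varphi(x_1)w_R(x_2)\,d\mu=\int_{\{y_2=0\}}\check\varphi(y_1)\,d\wh\mu .
\]
\end{Lem}

\begin{proof}
The integral on the left is $\int\check\varphi(y_1)\check w(Ry_2)\,d\wh\mu$, and dominated convergence applies.
\end{proof}

Let $\nu$ be a positive Radon measure on $V$ which is invariant under a closed cocompact subgroup $H$. For a bounded $H$-invariant Borel function $F$, its \textit{mean} is $\nu[F]=\lim_{R}\int Fw_R\,d\nu$. It equals the integral of $F$ over a cell of any lattice in $H$, divided by the volume of the cell. Poisson summation gives
\begin{equation}\label{E:periodic}
 \int\wh\varphi\,d\nu=\sum_{y\in H^\perp}\varphi(y)\,\nu\big[e(-\la\,\cdot\,,y\ra)\big],
\end{equation}
where $H^\perp$ is the discrete group of vectors which pair integrally with $H$.

\subsection{Lattices with profinite generators}

Let $\calR$ be the set of pairs $(N,\eta)$, where $N\subset\R^n$ is a lattice of rational covolume and $\eta\in\wh N^m$ generates the $\wh\Z$-module $\wh N$. We write the pair as $\eta$, and the lattice as $N(\eta)$. A matrix $Y\in M_{n,m}$ which spans a lattice of rational covolume defines a point $[Y]\in\calR$.

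Here is an adelic description. Let $G^1$ be the group of $n\times n$ matrices of determinant $\pm1$. Let $M^\circ\subset M_{n,m}(\A_f)$ be the set of matrices whose columns generate an open subgroup. We topologize it as the disjoint union of the compact sets on which this subgroup is fixed. Then
\[
 \calR=\big(G^1(\R)\times M^\circ\big)/G^1(\Q),\qquad \gamma\cdot(g,\eta)=(g\gamma^{-1},\gamma\eta),
\]
and the action is free and proper. Thus $\calR$ is locally compact, and $|N(\eta)|$ is locally constant on it. The group $\GL_m(\A_f)$ acts on the right, and $\GL_m(\wh\Z)$ is transitive on the fibers of $\eta\mapsto N(\eta)$.

Let $L$ be a lattice of rational covolume. A random element of $\wh L^m$ fails to generate $L/pL$ with probability $O(p^{n-1-m})=O(p^{-2})$. So the Haar probability measure of $\wh L^m$ defines a probability measure $\lambda_L$ on $\calR$, and the set $\{N(\eta)=L\}$ has positive mass, independent of $L$. For $X\in(\Q L)^m$ and a function $\psi$ on $\calR$, put
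\[
 J_\psi(L,X)=|L|^m\int\psi(\eta)\,e(-\la X,\eta\ra)\,d\lambda_{L^*}(\eta).
\]
The pairing takes values in $\A_f/\wh\Z=\Q/\Z$. If $L\subset\Q^n$, then $|L|^m\lambda_{L^*}$ is the restriction to $(\wh{L^*})^m$ of the standard Haar measure of $M_{n,m}(\A_f)$.

\begin{Lem}\label{L:sieve}
Let $w'$ be a window on $M_{n,m}$ supported on matrices of rank $n$. For $\psi\in C_c(\calR)$ we have
\[
 \lim_{S\to\infty}\sum_{Y\in(L^*)^m}w'_S(Y)\,\psi([Y])\,e(-\la X,Y\ra)=J_\psi(L,X).
\]
\end{Lem}

\begin{proof}
Only finitely many sublattices $N=\spn Y$ contribute. After choosing a basis of $N$, we must count integral matrices in a given congruence class which have rank $n$ modulo every prime. The locus of smaller rank has codimension $m-n+1\geq2$. By Ekedahl's sieve \cite{Eke}, in the form of \cite[Thm. 3.3]{Bha}, the number of integral matrices of size $O(S)$ which lie in this locus modulo some prime $p>M$ is $O(S^{nm}/M+S^{nm-1})$. Hence the density is the product of the local densities, as required.
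\end{proof}

\subsection{The functional equation of Godement--Jacquet}

Fix a prime $p$ and an additive character $e_p$ of $\Q_p$ with kernel $\Z_p$. On a space of $p$-adic matrices we use the self-dual measure and put $\calF\Phi(X)=\int\Phi(Y)e_p(\la X,Y\ra)\,dY$. For a matrix $X$ with $n$ rows, let $v(X)\in\Z\cup\{\infty\}$ be the least valuation of its $n\times n$ minors. For a lattice $L\subset\Q_p^n$, let $v(L)$ be the value of $v$ on a basis.

Let $G=\GL_n(\Q_p)$. To $\Phi\in\calS(M_{n,n}(\Q_p))$ we attach two functions on $G$:
\[
 \Phi^\sharp(g)=|\det g|^{\frac n2}\Phi(g),\qquad \Phi^\flat(g)=|\det g|^{-\frac n2}\calF\Phi(g^{-t}).
\]
If $F$ is either of them, its restriction $F_i$ to $\{v=i\}$ lies in $\calS(G)$. For an irreducible smooth representation $\pi$ of $G$, put $Z(F,\pi)=\sum_i\pi(F_i)T^i$. The following is the local functional equation \cite[Thm. 3.3]{GJ} in the variable $T=p^{\frac12-s}$. We combine it with the multiplicativity of $\gamma$-factors \cite{GJ,Jac}, and with the fact that a supercuspidal representation other than an unramified character of $\Q_p^\times$ has positive conductor \cite{JPS}.

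\begin{Thm}\label{T:GJ}
The series $Z(\Phi^\sharp,\pi)$ and $Z(\Phi^\flat,\pi)$ are the expansions of rational functions at $T=0$ and at $T=\infty$ respectively. These functions satisfy
\[
 Z(\Phi^\flat,\pi)=\varepsilon(\pi)\,T^{\mathfrak c(\pi)}\prod_\chi\frac{1-p^{-\frac12}\chi(p)T}{1-p^{-\frac12}\chi(p)^{-1}T^{-1}}\cdot Z(\Phi^\sharp,\pi),
\]
where $\chi$ runs, with multiplicity, over the unramified characters of $\Q_p^\times$ in the supercuspidal support of $\pi$. If $\pi$ has a non-zero Iwahori fixed vector, then $\varepsilon(\pi)=1$ and $\mathfrak c(\pi)=0$. Otherwise $\mathfrak c(\pi)$ is a positive integer.
\end{Thm}

We also use the Bernstein center \cite{Ber}. A function $\mathfrak z$ of the supercuspidal support which is regular on each Bernstein component acts on $\calS(G)$. This action commutes with left and right translations and satisfies $\pi(\mathfrak z F)=\mathfrak z(\pi)\pi(F)$. Finally, a function $F\in\calS(G)$ with $\pi(F)=0$ for all irreducible $\pi$ is zero.

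\section{Test functions at the finite places}\label{S:test}

\subsection{A local uncertainty principle}

We first cancel the denominator in Theorem \ref{T:GJ} by an element of the Bernstein center. This point of view on $\gamma$-factors is that of Braverman--Kazhdan \cite{BK}.

\begin{Lem}\label{L:square}
Fix $i\in\Z$. To each $\varphi\in\calS(G)$ supported on $\{v=i\}$ one can attach $\Phi\in\calS(G)$, linearly and compatibly with right translations by $\GL_n(\Z_p)$, such that:
\begin{enumerate}
\item $\Phi-\varphi$ is supported on $\{v<i\}$;
\item $\calF\Phi$ vanishes on $\{v>-i\}$;
\item if $i=0$, then $\calF\Phi(g)=\varphi(g^{-t})$ whenever $v(g)=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathfrak z(\pi)=\prod_\chi(1-p^{-\frac12}\chi(p)^{-1})$, and define $\Phi_1$ by $\Phi_1^\sharp=\mathfrak z\varphi^\sharp$. Twisting $\pi$ by unramified characters, we get
\[
 Z(\Phi_1^\sharp,\pi)=T^i\prod_\chi\big(1-p^{-\frac12}\chi(p)^{-1}T^{-1}\big)\,\pi(\varphi^\sharp).
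\]
Theorem \ref{T:GJ} then gives
\[
 Z(\Phi_1^\flat,\pi)=\varepsilon(\pi)\,T^{i+\mathfrak c(\pi)}\prod_\chi\big(1-p^{-\frac12}\chi(p)T\big)\,\pi(\varphi^\sharp).
\]
Comparing coefficients, we see that $\Phi_1$ satisfies (1), and satisfies (2) on $G$. Since $\calF\Phi_1$ is locally constant, it also vanishes on singular matrices. For $i\neq0$ we take $\Phi=\Phi_1$.

Let $i=0$, write $\varphi^\iota(g)=\varphi(g^{-t})$, and let $\mathfrak e$ be the central idempotent of the Iwahori block. It commutes with $\iota$ and preserves functions supported on $\{v=0\}$. The second formula shows that $\calF\Phi_1=(\mathfrak e\varphi)^\iota$ on $\{v=0\}$. Let $\Phi_2$ be obtained by the same construction from $(\varphi-\mathfrak e\varphi)^\iota$. This function is killed by $\mathfrak e$, so $\calF\Phi_2$ is supported on $\{v<0\}$, and so is $\calF^{-1}\Phi_2$. Then $\Phi=\Phi_1+\calF^{-1}\Phi_2$ has all three properties.
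\end{proof}

Now we pass to rectangular matrices. Let $\Omega\subset M_{n,m}(\Q_p)$ be the set of matrices of rank $n$. Let $\calB=\{b\in M_{n,m}(\Z_p)\mid v(b)=0\}$, with its invariant probability measure $db$. In polar coordinates we have
\begin{equation}\label{E:polar}
 \int F(Y)\,dY=\kappa\int_\calB\int_{M_{n,n}(\Q_p)}F(gb)\,|\det g|^{m-n}\,dg\,db,
\end{equation}
where $dg$ is the additive measure and $\kappa=\operatorname{vol}(\calB)/\operatorname{vol}(\GL_n(\Z_p))$. We call $\Phi\in\calS(\Omega)$ \textit{null} if $\calF\Phi$ vanishes on $\{v\geq0\}$.

\begin{Prop}\label{P:local}
Let $D$ be a distribution on $\Omega$ which vanishes on $\{v<0\}$ and kills all null functions.
\begin{enumerate}
\item The restriction of $D$ to $\{v=0\}$ is invariant under $\GL_m(\Z_p)$.
\item If $i\geq1$ and $D$ vanishes on $\{v<i\}$, then $D$ vanishes on $\{v=i\}$.
\end{enumerate}
\end{Prop}

\begin{proof}
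Let $\varphi\in\calS(\Omega)$ be supported on $\{v=i\}$. For $b\in\calB$, apply Lemma \ref{L:square} to $g\mapsto\varphi(gb)|\det g|^{m-n}$, and call the result $\Phi_b$. By equivariance, the formula $\Phi(gb)=\Phi_b(g)|\det g|^{n-m}$ defines a function $\Phi\in\calS(\Omega)$. The difference $\Phi-\varphi$ is supported on $\{v<i\}$, and \eqref{E:polar} gives
\[
 \calF\Phi(X)=\kappa\int_\calB\calF\Phi_b(Xb^t)\,db .
\]
Since $v(Xb^t)\geq v(X)$, this vanishes on $\{v>-i\}$. So $\Phi$ is null when $i\geq1$, which proves (2).

For (1), note that the hypotheses are stable under left translation by any $g\in G$ with $v(g)=0$. So it suffices to consider $\varphi$ supported on $\calB$. By Lemma \ref{L:square}(3), for $v(X)=0$ we have
\[
 \calF\Phi(X)=\kappa\int_{v(Xb^t)=0}\varphi\big((Xb^t)^{-t}b\big)\,db .
\]
This is zero unless $X\in\calB$, in which case it equals
\[
 \calA\varphi(X):=\text{the mean of $\varphi$ over }\{Y\in\calB\mid XY^t=1\}.
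\]
Indeed, by $\GL_m(\Z_p)$-equivariance it is enough to check this at $X=(1,0)$. There, writing $b=(b_1,b_2)$, the block $b_1$ lies in $\GL_n(\Z_p)$ with probability $1/\kappa$, and $(Xb^t)^{-t}b=(1,b_1^{-1}b_2)$.

Construct $\Phi'$ from $\calA\varphi$ in the same way, using the inverse additive character. Then $\Phi-\calF^{-1}\Phi'$ is null, and it equals $\varphi-\calA^2\varphi$ on $\{v\geq0\}$. Therefore $D(\varphi)=D(\calA^2\varphi)$.

The pairs $(X,Y)\in\calB^2$ with $XY^t=1$ form one orbit of $\GL_m(\Z_p)$, and this orbit is stable under exchanging $X$ and $Y$. Hence $\calA$ is a self-adjoint contraction of $L^2(\calB)$. It preserves the finite dimensional space of functions of any given level. So $\calA^{2j}\varphi$ converges in such a space to a function $\varphi_\infty$ with $\|\calA\varphi_\infty\|=\|\varphi_\infty\|$. This equality forces $\varphi_\infty$ to be constant on each set $\{Y\mid XY^t=1\}$. Thus $h\mapsto\varphi_\infty((1,0)h)$ is left invariant under both unipotent subgroups of $\GL_m(\Z_p)$ of block type $(n,m-n)$. These generate $\SL_m(\Z_p)$, which is transitive on $\calB$. Hence $\varphi_\infty$ is constant, and $D(\varphi)=D(1_\calB)\int\varphi\,db$.
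\end{proof}

\subsection{A function with constant Fourier transform}

The next construction is a M\"obius inversion over sublattices. It is the counterpart of the inversion over subspaces in \cite{CJJ2}.

\begin{Lem}\label{L:rho}
There is a function $\rho_p:\Z\to\R$, with $\rho_p(i)=1$ for $i\geq0$ and $|\rho_p(i)|<1$ for $i<0$, which has the following property. For every locally constant function $\chi$ on $G\backslash\Omega$, the integral
\[
 \int_{(L^*)^m}\rho_p(v(Y))\,p^{-nv(Y)}\chi(Y)\,e_p(\la X,Y\ra)\,dY
\]
takes the same value for all lattices $L\subset\Q_p^n$ and all $X\in M_{n,m}(\Q_p)$ with $v(L+\spn X)\geq0$.
\end{Lem}

\begin{proof}
Put $B(T)=\prod_{j=0}^{n-1}(1-p^jT)=\sum_jB_jT^j$. If $s_l$ is the number of sublattices of index $p^l$ in $\Z_p^n$, then $\sum_ls_lT^l=1/B(T)$. Define
\[
 \rho_p(i)=B(p^{-k})^{-1}\sum_jB_j\,p^{-k\max(j,-i)} .
\]
This is $1$ for $i\geq0$. Since $\sum_{j<n}p^{j-k}\leq\frac14$, we have $B(p^{-k})\geq\frac34$. For $i<0$ the sum has absolute value at most $p^{-k}+e^{1/4}-1<\frac12$. So $|\rho_p(i)|<1$.

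We have $B(p^{-k})\rho_p(i)p^{-ik}=\sum_jB_j\min(1,p^{-(i+j)k})$. Consequently
\[
 \sum_{l\geq0}s_l\,\rho_p(i+l)\,p^{-(i+l)k}=B(p^{-k})^{-1}\min(1,p^{-ik}).
\]
Put $F(g)=\rho_p(v(g))|\det g|^m$ on $M_{n,n}(\Q_p)$. Sorting matrices by their span, we see that $\int_{N^n}F\,dg$ has the same value $C$ for all lattices $N$ with $v(N)\leq0$.

For $Z\in M_{n,n}(\Q_p)$, let $I(Z)=\int_{(L^*)^n}F(g)e_p(\la Z,g\ra)\,dg$. This is invariant under translation by $L^n$ and under right multiplication by $\GL_n(\Z_p)$. The latter group is transitive on the surjections from $\Z_p^n$ to a given finite module. So for fixed $L$, the number $I(Z)$ depends only on $L'=L+\spn Z$. The mean of $I$ over $(L'/L)^n$ is the integral of $F$ over $(L'^*)^n$, which is $C$ if $v(L')\geq0$. By induction on $[L':L]$, we get $I(Z)=C$ whenever $v(L')\geq0$. By \eqref{E:polar}, the integral in the lemma is
\[
 \kappa\int_\calB\chi(b)I(Xb^t)\,db=\kappa C\int_\calB\chi(b)\,db .\qedhere
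\]
\end{proof}

For $r\in\Q_{>0}$ put $\rho(r)=\prod_p\rho_p(\operatorname{ord}_pr)$. Then
\begin{equation}\label{E:rho}
 \rho(r)=1\ \text{ if } r\in\Z,\qquad |\rho(r)|<1\ \text{ otherwise}.
\end{equation}

\subsection{Flat functions}

Let $\psi$ be a continuous function on $\calR$ such that $\psi(\eta)|N(\eta)|^n$ is bounded. We say that $\psi$ is \textit{flat with value $I$} if $J_\psi(L,X)=I$ whenever the lattice $L+\spn X$ has integer covolume. In that case $\int\psi\,d\lambda_\Lambda=I$ for all $\Lambda\in\calL$.

\begin{Prop}\label{P:flat}
\begin{enumerate}
\item For each $c\in\GL_m(\Q)$, the function $\rho(|N(\eta)|)\,|N(\eta c)|^{-n}$ is flat.
\item Let $\lambda$ be a positive Radon measure on $\calR$ which is carried by $\{|N(\eta)|\in\Z\}$ and kills all compactly supported flat functions with value $0$. Then $\lambda=\int\lambda_\Lambda\,dQ(\Lambda)$ for a positive Radon measure $Q$ on $\calL$.
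\end{enumerate}
\end{Prop}

\begin{proof}
(1) The function is invariant under $G^1(\R)$, so we may take $L\subset\Q^n$. The ratio $|N(\eta)|/|N(\eta c)|$ is bounded, which gives the growth condition. By dominated convergence, $J_\psi(L,X)$ is the product over $p$ of the integrals in Lemma \ref{L:rho}, with $\chi(Y)=p^{n(v(Y)-v(Yc))}$. Each factor is independent of $(L,X)$.

(2) Fix $p$ and write $G^1(\R)\times M^\circ=\Omega\times\Omega'$, where $\Omega'$ collects the components away from $p$. Lift $\lambda$ to this space. For $F\in C_c(\Omega')$, let $D_F(\Phi)$ be the integral of $\Phi\otimes F$ against the lift. It equals $\int\psi\,d\lambda$, where $\psi\in C_c(\calR)$ is the sum of the $G^1(\Q)$-translates of $\Phi\otimes F$.

Suppose that $\Phi$ is null and that $L+\spn X$ has integer covolume. Only finitely many translates contribute to $J_\psi(L,X)$. For each of them, the factor at $p$ is the mean of $\calF\Phi$ over a $G^1(\Q)$-translate of $X+(L\otimes\Z_p)^m$. This set lies in $\{v\geq0\}$, so the factor is zero. Thus $\psi$ is flat with value $0$, and Proposition \ref{P:local} applies to $D_F$.

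By Proposition \ref{P:local}(1), the restriction of $\lambda$ to $\{|N(\eta)|=1\}$ is invariant under every $\GL_m(\Z_p)$, and hence under $\GL_m(\wh\Z)$. So there is a positive Radon measure $Q$ on $\calL$ such that $\lambda'=\lambda-\int\lambda_\Lambda\,dQ$ vanishes on this set. The signed Radon measure $\lambda'$ is again carried by integer covolumes, and kills the same functions. Suppose that $r>1$ is the least integer such that $\lambda'$ is non-zero on $\{|N(\eta)|=r\}$. Choose $p$ dividing $r$, and let $F$ be supported where the prime-to-$p$ part of the covolume equals that of $r$. The distribution $D_F$ attached to $\lambda'$ vanishes on $\{v<\operatorname{ord}_pr\}$. By Proposition \ref{P:local}(2) it also vanishes on $\{v=\operatorname{ord}_pr\}$. As this holds for all such $F$, we have a contradiction.
\end{proof}

\section{Measures invariant under shears}\label{S:shear}

Write $X=(X_1,X_2)$ and $Y=(Y_1,Y_2)$ according to $M_{n,k}=M_{n,n}\times M_{n,m}$. Let $U\subset\GL_k(\Z)$ be the abelian group of shears
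\[
 (X_1,X_2)\longmapsto(X_1,X_2+X_1a),\qquad a\in M_{n,m}(\Z).
\]
The dual action is $(Y_1,Y_2)\mapsto(Y_1-Y_2a^t,Y_2)$. Throughout this section, $\mu$ is a $U$-invariant admissible measure. We fix windows $w$ on $M_{n,n}$ and $w'$ on $M_{n,m}$, both supported on matrices of rank $n$.

\subsection{The partial Fourier transform}

Disintegrate $\mu$ over $X_1$ on $\{\rk X_1=n\}$, and $\wh\mu$ over $Y_2$ on $\{\rk Y_2=n\}$:
\[
 d\mu=d\mu_{X_1}(X_2)\,d\alpha(X_1),\qquad d\wh\mu=d\nu_{Y_2}(Y_1)\,d\beta(Y_2).
\]
Almost everywhere, $\mu_{X_1}$ is invariant under $(\spn X_1)^m$, and $\nu_{Y_2}$ is invariant under the closure of $(\spn Y_2)^n$. Both groups are cocompact, so we can normalize by $\mu_{X_1}[1]=\nu_{Y_2}[1]=1$. When $X_1$ and $Y_2$ stay in compact sets, these groups contain lattices with cells of bounded diameter, so the limits defining the two means are uniform. Hence $\alpha$ and $\beta$ are Radon measures on the rank $n$ loci, and they are given there by Lemma \ref{L:marginal}:
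\[
 \int\varphi\,d\alpha=\int_{\{Y_2=0\}}\check\varphi(Y_1)\,d\wh\mu,\qquad
 \int\varphi\,d\beta=\int_{\{X_1=0\}}\wh\varphi(X_2)\,d\mu .
\]
In particular,
\begin{equation}\label{E:density}
 \lim_{R\to\infty}\int w_R\,d\alpha=\wh\mu(\{0\}),\qquad \lim_{S\to\infty}\int w'_S\,d\beta=\mu(\{0\}).
\end{equation}

\begin{Lem}\label{L:match}
\begin{enumerate}
\item Outside a $\beta$-null set, the measures $\nu_{Y_2}$ are uniformly translation bounded.
\item Let $H(X_1,Y_2)$ be a bounded Borel function with compact support in $\{\rk X_1=\rk Y_2=n\}$. Then
\[
 \int\sum_{Y_2}H\cdot\mu_{X_1}\big[e(-\la\,\cdot\,,Y_2\ra)\big]\,d\alpha(X_1)
 =\int\sum_{X_1}H\cdot\nu_{Y_2}\big[e(\la X_1,\,\cdot\,\ra)\big]\,d\beta(Y_2),
\]
where both sums are subject to $X_1^tY_2\in M_{n,m}(\Z)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Take $\theta$ on $M_{n,n}$ as in the proof of Lemma \ref{L:tame}. On $\calX_\delta$ we have $\theta(X_1)=0$ unless $X_1=0$. Hence for all $Z$ and all test functions $\varphi$ on the rank $n$ locus,
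\[
 \int\wh\theta(Y_1-Z)\varphi(Y_2)\,d\wh\mu=\int_{\{X_1=0\}}\wh\varphi(X_2)\,d\mu=\int\varphi\,d\beta .
\]
So for almost every $Y_2$ we have $\int\wh\theta(Y_1-Z)\,d\nu_{Y_2}=1$ for all rational $Z$.

(2) The number of terms in either sum is bounded on compact sets, so both sides are complex Radon measures evaluated on $H$. It suffices to take $H=\varphi_1\otimes\varphi_2$ with smooth factors. By \eqref{E:periodic}, the two sides are then $\int\varphi_1\otimes\wh\varphi_2\,d\mu$ and $\int\check\varphi_1\otimes\varphi_2\,d\wh\mu$, which are equal.
\end{proof}

\subsection{The limit measure}

Let $\calT$ be the torus bundle over $\calR$ of pairs $(\eta,y)$ with $y\in(\R^n/N(\eta))^n$. Define positive measures $\sigma_S$ on $\calT$ by
\[
 \int F\,d\sigma_S=\int w'_S(Y_2)\,\nu_{Y_2}\big[F([Y_2],\,\cdot\,)\big]\,d\beta(Y_2).
\]
Here we integrate only over those $Y_2$ which span a lattice of rational covolume. By \eqref{E:density}, there is a sequence $S\to\infty$ along which $\sigma_S$ converges vaguely to a measure $\sigma$ with
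\begin{equation}\label{E:mass}
 \sigma(\calT)\leq\mu(\{0\}).
\end{equation}
From now on $S$ runs through this sequence.

Let $\calT_{\rm tor}$ be the set of $(\eta,y)$ with $y$ torsion. On it we have the lattice $N(\eta,y)=N(\eta)+\spn y$. For $a\in M_{n,m}(\Q)$ and $N=N(\eta)$, the matrix $\eta a^t$ has a class in
\[
 \big((N\otimes\A_f)/\wh N\big)^n=(\Q N/N)^n .
\]
So $\calT_a=\{y=\eta a^t\}$ is the graph of a continuous section of $\calT\to\calR$. It depends only on $a$ modulo $M_{n,m}(\Z)$, and the sets $\calT_a$ cover $\calT_{\rm tor}$.

Given $a$, choose $c\in\GL_m(\Q)$ with $c\Z^m=a^t\Z^n+\Z^m$. Then $c^{-1}$ is integral, and $d=|\det c|^{-1}$ is an integer such that $d\cdot c$ is integral. We can write $(a^t,1)=cb$ with $b\in M_{m,k}(\Z)$. On $\calT_a$ we have $N(\eta,y)=N(\eta c)$. Define a Radon measure $\sigma^a$ on $\calR$ by
\[
 \int\psi\,d\sigma^a=d^n\int_{\calT_a}\psi(\eta c)\,|N(\eta)|^n\,d\sigma .
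\]
It determines the restriction of $\sigma$ to $\calT_a$.

\begin{Prop}\label{P:transfer}
If $\psi$ is flat with value $I$, then $\int\psi\,d\sigma^a=\wh\mu(\{0\})\,I$.
\end{Prop}

\begin{proof}
Put $\psi^c(\eta)=\psi(\eta c)$. We first claim that
\begin{equation}\label{E:twist}
 J_{\psi^c}(L,X_1a+X_2)=d^{-n}I,\qquad L=\spn X_1,
\end{equation}
for all $X\in\calX_\delta$ with $X_1$ invertible. Note that $X_1a+X_2=Xb^tc^t$. Substitute $\eta'=\eta c$, which multiplies the Haar measure by $d^n$. The new domain $(\wh{L^*})^mc$ is the annihilator of $L^mc^{-t}$, and $(dL)^m\subset L^mc^{-t}\subset L^m$. Expanding its indicator function in characters, we find that the left side of \eqref{E:twist} is $d^{-n}$ times the mean of $J_\psi(dL,Xb^t+Z)$ over $Z\in L^mc^{-t}/(dL)^m$. The lattice $dL+\spn(Xb^t+Z)$ is contained in $\spn X$, so its covolume is an integer. Hence every term equals $I$, and the claim follows.

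Let $\xi\in C_c(\calR)$ with $0\leq\xi\leq1$. Apply Lemma \ref{L:match}(2) to
\[
 H=w_R(X_1)\,w'_S(Y_2)\,(\xi\psi^c)([Y_2])\,e(-\la X_1a,Y_2\ra),
\]
taken to be zero when $[Y_2]$ is not defined. Let $S\to\infty$ with $R$ fixed. On the left, the sums over $Y_2$ are uniformly bounded, and Lemma \ref{L:sieve} gives their limits. On the right we have the integral of a function in $C_c(\calT)$ against $\sigma_S$. We obtain
\begin{equation}\label{E:finiteR}
 \int w_R(X_1)\,\mu_{X_1}\big[J_{\xi\psi^c}(L,X_1a+\,\cdot\,)\big]\,d\alpha
 =\int\xi\,\psi^c\,|N|^nK_R\,d\sigma .
\end{equation}
Here $N=N(\eta)$, and by Poisson summation
\begin{align*}
 K_R(\eta,y)&=|N|^{-n}\sum_{X_1\in(N^*)^n}w_R(X_1)\,e(\la X_1,y-\eta a^t\ra)\\
 &=\sum_{Z\in N^n}\check w\big(R(y-\eta a^t+Z)\big).
\end{align*}

If the first sum has a non-zero term, then $N^*$ contains $n$ independent vectors of length $O(R)$. In that case $N^*$ has $O(R^n|N|)$ points of length $O(R)$. So $K_R$ is bounded independently of $R$, $\eta$ and $y$. The second sum shows that $K_R\to1_{\calT_a}$ pointwise as $R\to\infty$.

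Now let $\xi$ increase to $1$ in \eqref{E:finiteR}. Since $\psi^c|N|^n$ is bounded, and $|L|$ is bounded on the support of $w_R$, dominated convergence applies on both sides. By \eqref{E:twist},
\[
 d^{-n}I\int w_R\,d\alpha=\int\psi^c\,|N|^nK_R\,d\sigma .
\]
Letting $R\to\infty$ and using \eqref{E:density}, we get the result.
\end{proof}

For $\Lambda\in\calL$, let $\sigma_\Lambda$ be the probability measure on $\calT_{\rm tor}$ under which $\eta$ has law $\lambda_\Lambda$ and, given $\eta$, the point $y$ is uniform in $(\Lambda/N(\eta))^n$. The conditional probability of $\calT_a$ is $|N(\eta)|^{-n}$ if $\eta\in\wh\Lambda^mc^{-1}$, and is zero otherwise. This subgroup has index $d^n$ in $\wh\Lambda^m$. Hence the operation $\sigma\mapsto\sigma^a$ gives
\begin{equation}\label{E:model}
 (\sigma_\Lambda)^a=\lambda_\Lambda .
\end{equation}

\begin{Prop}\label{P:limit}
We have $\wh\mu(\{0\})\leq\mu(\{0\})$. If both numbers equal $1$, then $\sigma=\int\sigma_\Lambda\,dQ(\Lambda)$ for a probability measure $Q$ on $\calL$.
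\end{Prop}

\begin{proof}
By Proposition \ref{P:flat}(1), the function $\psi(\eta)=\rho(|N(\eta)|)\,|N(\eta c^{-1})|^{-n}$ is flat. Its value is $\int\psi\,d\lambda_{\Z^n}$, which equals $d^n\sigma_{\Z^n}(\calT_a)$ by \eqref{E:model} and \eqref{E:rho}. So Proposition \ref{P:transfer} reads
\[
 \int_{\calT_a}\rho(|N(\eta,y)|)\,d\sigma=\wh\mu(\{0\})\,\sigma_{\Z^n}(\calT_a).
\]
For a positive integer $A$, sum this over $a\in A^{-1}M_{n,m}(\Z)/M_{n,m}(\Z)$. These sets $\calT_a$ cover $\{Ay=0\}$ exactly $A^{n(m-n)}$ times. Taking $A=j!$ and $j\to\infty$, we get
\[
 \int_{\calT_{\rm tor}}\rho(|N(\eta,y)|)\,d\sigma=\wh\mu(\{0\}).
\]
The inequality now follows from \eqref{E:rho} and \eqref{E:mass}.

Suppose that both numbers equal $1$. Then $\sigma$ is a probability measure, carried by the part of $\calT_{\rm tor}$ where $|N(\eta,y)|$ is an integer. By Propositions \ref{P:transfer} and \ref{P:flat}(2), each $\sigma^a$ has the form $\int\lambda_\Lambda\,dQ_a$. By \eqref{E:model}, this means that $\sigma=\int\sigma_\Lambda\,dQ_a$ on $\calT_a$.

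It remains to show that $Q_a$ does not depend on $a$. It is enough to compare $a$ with a matrix $a'$ which differs from it only in the $j$-th column. Put
\[
 \calT'=\calT_a\cap\calT_{a'}\cap\{|N(\eta,y)|=1\}.
\]
On $\calT'$ we have $N(\eta,y)=\Lambda$ almost surely for $\sigma_\Lambda$, and $t=\sigma_\Lambda(\calT')$ is independent of $\Lambda$. So the image of $\sigma|_{\calT'}$ in $\calL$ is equal to both $tQ_a$ and $tQ_{a'}$.

We check that $t>0$. Since $m-1\geq n$, there is a generating tuple in $\Lambda^m$ whose product with $c^{-1}$ has zero $j$-th column. Let $\eta'\in\wh\Lambda^m$ be any generating tuple congruent to it modulo a sufficiently divisible integer, and put $\eta=\eta'c^{-1}$. Then $N(\eta)\supset d\Lambda$ and $\eta(a-a')^t\in(d\wh\Lambda)^n$, so $(\eta,\eta a^t)\in\calT'$. Such tuples $\eta'$ have positive $\lambda_\Lambda$-measure. Thus $t>0$ by \eqref{E:model}.
\end{proof}

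\subsection{Recovering the measure from its limit}

\begin{Prop}\label{P:recover}
Suppose that $\wh\mu(\{0\})=\mu(\{0\})=1$. Then there is a probability measure $P$ on $\calL_\delta$ such that $\mu=\mu_P$ on $\{\rk X_2=n\}$.
\end{Prop}

\begin{proof}
Let $P$ be the image under $\Lambda\mapsto\Lambda^*$ of the measure $Q$ in Proposition \ref{P:limit}.

\smallskip
$\bullet$ \textit{Step 1: $\mu=\mu_P$ on $\{\rk X_1=n\}$.} Fix $a\in M_{n,m}(\Q)$ and $\varphi\in C_c^\infty(M_{n,n})$. The coordinates $(Y_1-Y_2a^t,Y_2)$ are dual to $(X_1,X_2+X_1a)$. Lemma \ref{L:marginal}, applied to $\wh\mu$, gives
\begin{equation}\label{E:slice}
 \int_{\{X_2=-X_1a\}}\varphi(X_1)\,d\mu=\lim_{S}\int w'_S(Y_2)\int\wh\varphi(Y_1-Y_2a^t)\,d\nu_{Y_2}\,d\beta .
\end{equation}
By Lemma \ref{L:match}(1), the inner integral is bounded by a constant $C$, even with $|\wh\varphi|$ in place of $\wh\varphi$. When $[Y_2]$ is defined, it is the $\nu_{Y_2}$-mean of the continuous function
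\[
 F(\eta,y)=|N(\eta)|^n\sum_{Z\in N(\eta)^n}\wh\varphi(y-\eta a^t+Z).
\]
Let $\xi\in C_c(\calR)$ with $0\leq\xi\leq1$. Then $\int\xi|F|\,d\sigma\leq C$. By \eqref{E:density}, the limit in \eqref{E:slice} differs from $\int\xi F\,d\sigma$ by at most $C(1-\int\xi\,d\sigma)$. Since $\sigma$ has mass $1$, we conclude that $F$ is $\sigma$-integrable and that the limit is $\int F\,d\sigma$.

We compute $\int F\,d\sigma_\Lambda$. Averaging over $y$ gives
\[
 \sum_{Z\in\Lambda^n}\wh\varphi(Z-\eta a^t)=\sum_{X_1\in(\Lambda^*)^n}\varphi(X_1)\,e(\la X_1a,\eta\ra).
\]
Averaging over $\eta\in\wh\Lambda^m$ then keeps exactly the terms with $X_1a\in(\Lambda^*)^m$. It follows that $\mu$ and $\mu_P$ agree on the subspace $\{X_2=-X_1a\}$. The case $a=0$ shows that $P$ is carried by $\calL_\delta$. Every $X\in\calX_\delta$ with $X_1$ invertible lies in one of these countably many subspaces, so Step 1 is proved.

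\smallskip
$\bullet$ \textit{Step 2: a differential equation.} The measure $\tau=\mu-\mu_P$ is tame. It vanishes near $0$ and on $\{\rk X_1=n\}$. Apply Lemma \ref{L:marginal} to $\tau$ in the coordinates $(X_1,X_2+X_1a)$, with the window $w$ in the variable $X_1$. The left side is zero, so $\wh\tau$ vanishes on $\{Y_1=Y_2a^t\}$ for every rational $a$. On $\{\rk Y_2=n\}$, the measure $\wh{\mu_P}$ is carried by the union of these subspaces. Since $\wh\mu\geq0$, we get $\wh\tau\geq0$ on $\{\rk Y_2=n\}$.

Let $\Delta$ be an $n\times n$ minor, viewed as a polynomial on $M_{n,m}$. Then $\Delta(Y_2)^2\,\wh\tau$ is a positive measure, and it is the Fourier transform of a distribution vanishing near $0$. By Lemma \ref{L:tame}(2) it is zero. Hence $\Delta(Y_2)\wh\tau=0$, that is,
\[
 \Delta(\partial/\partial X_2)\,\tau=0 .
\]

\smallskip
$\bullet$ \textit{Step 3: unique continuation.} Let $l$ be a non-zero integer and put $s(X)=\Delta(X_2)-l$. Let $\varphi$ be a test function on the open set $\{|s|<1\}$. In this set $\tau$ is carried by $\{s=0\}$, because minors are integers on $\calX_\delta$. The gradient of a determinant is its cofactor matrix, so $\Delta(\nabla s)=l^{n-1}$ on $\{s=0\}$. Therefore
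\[
 0=\int\Delta(\partial/\partial X_2)(s^n\varphi)\,d\tau=n!\,l^{n-1}\int\varphi\,d\tau .
\]
As $\Delta$ and $l$ vary, this shows that $\tau=0$ on $\{\rk X_2=n\}$.
\end{proof}

\section{Proof of the main theorem I}\label{S:I}

In this section $\mu$ is an arbitrary admissible measure.

\subsection{Averaging over shears}

\begin{Lem}\label{L:average}
There is a $U$-invariant admissible measure $\mu'$ which agrees with $\mu$ on $\{X_1=0\}$ and satisfies $\wh{\mu'}(\{0\})\geq\wh\mu(\{0\})$.
\end{Lem}

\begin{proof}
Consider the convex set of all admissible $\mu'$ with the last two properties. It contains $\mu$ and is stable under $U$. By Lemma \ref{L:tame}(1) its members are uniformly translation bounded, so vague convergence in it implies convergence as tempered distributions. The conditions on the Fourier side say that $\wh{\mu'}$ dominates a fixed point mass at $0$, and this is preserved in the limit. The condition on $\{X_1=0\}$ is also preserved, because this subspace meets $\calX_\delta$ in an open and closed subset. So the set is vaguely compact. As $U$ is abelian, the Markov--Kakutani theorem provides a fixed point.
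\end{proof}

Theorem \ref{T:Main-1}(1) follows by applying Proposition \ref{P:limit} to $\mu'$.

\subsection{Gluing rational subspaces}

Now suppose that $\wh\mu(\{0\})=\mu(\{0\})=1$. The same then holds for $\mu'$. By Proposition \ref{P:recover}, the measure $\mu$ agrees with a moment measure on the matrices of rank $n$ in $\{X_1=0\}$.

For a subspace $W\subset\Q^k$, let $V_W\subset M_{n,k}$ be the space of matrices with rows in $W\otimes\R$. The group $\GL_k(\Z)$ preserves our hypotheses on $\mu$, and it is transitive on the subspaces $W$ of dimension $m$. Hence for each such $W$ there is a probability measure $P_W$ on $\calL_\delta$ with $\mu=\mu_{P_W}$ on the matrices of rank $n$ in $V_W$.

Let $W_0$ have dimension $n$, and let the rows of $b$ be a basis of $W_0\cap\Z^k$. The restriction of a moment measure $\mu_P$ to $\{gb\mid g\in G^1(\R)\}$ is the lift of $P$ from $\calL=G^1(\R)/\GL_n(\Z)$. So this restriction determines $P$, which gives the uniqueness in the theorem. It also shows that $P_W=P_{W'}$ whenever $\dim(W\cap W')\geq n$. Any two subspaces of dimension $m$ are joined by a chain in which consecutive members meet in dimension $m-1\geq n$. Thus all the $P_W$ equal one measure $P$.

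A matrix of rank $n$ in $\calX_\delta$ has a rational row space, since its minors are integers. So it lies in one of the countably many spaces $V_W$. Therefore the tame measure $\tau=\mu-\mu_P$ is carried by the matrices of rank less than $n$.

\subsection{Matrices of smaller rank}

Let $\dim W_0=n$, and write $M_{n,k}=V_{W_0}\oplus V_{W_0^\perp}$. Since $\dim W_0^\perp\geq n$, there is a window on $V_{W_0^\perp}$ supported on matrices of rank $n$. If the component of $X$ in $V_{W_0^\perp}$ has rank $n$, then so does $X$. Hence Lemma \ref{L:marginal} shows that $\wh\tau$ vanishes on $V_{W_0}$.

The measure $\wh{\mu_P}$ is carried by the union of the countably many spaces $V_{W_0}$. So $\wh\tau$ is zero on this union and equals $\wh\mu$ outside it. In particular $\wh\tau\geq0$. Since $\tau$ vanishes near $0$, Lemma \ref{L:tame}(2) gives $\tau=0$. This proves Theorem \ref{T:Main-1}. \qed

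\section{Proof of the main theorem II}\label{S:II}

We deduce Theorem \ref{T:Main-2} by convex duality; compare the absence of a duality gap for packing bounds proved in \cite{CLS}. Write $E_\Psi(\Lambda)$ for the sum of $\Psi$ over $\Lambda^k\smallsetminus\{0\}$. If $f\in\calP$ and $f\leq\Psi$ on $\calX_\delta\smallsetminus\{0\}$, then for $\Lambda\in\calL_\delta$ we have
\[
 f(0)+E_\Psi(\Lambda)\geq\sum_{X\in\Lambda^k}f(X)=\sum_{Y\in(\Lambda^*)^k}\wh f(Y)\geq\wh f(0).
\]
So $\LP_k(\Psi)\leq\inf_{\calL_\delta}E_\Psi$, and only the reverse inequality needs a proof.

\subsection{Compactly supported objectives}

Let $\mathcal E$ be the space of even real functions in $C_c(\calX_\delta\smallsetminus\{0\})$. With $\theta$ as in the proof of Lemma \ref{L:tame}, the function
\[
 X\longmapsto2\theta(X)-\theta(X-Z)-\theta(X+Z)
\]
lies in $\calP$ and is non-positive on $\calX_\delta\smallsetminus\{0\}$. If $Z\in\calX_\delta\smallsetminus\{0\}$, it is negative near $Z$. Hence every $\Psi\in\mathcal E$ dominates a finite positive combination of such functions. So $\LP_k$ is finite on $\mathcal E$. It is also superadditive and positively homogeneous.

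Fix $\Psi\in\mathcal E$. By the Hahn--Banach theorem, there is a linear functional $\ell\geq\LP_k$ on $\mathcal E$ with $\ell(\Psi)=\LP_k(\Psi)$. Taking $f=0$ in the definition of $\LP_k$, we see that $\ell$ is positive. So it is given by an even positive Radon measure on $\calX_\delta\smallsetminus\{0\}$. Let $\mu$ be this measure plus a unit mass at $0$.

Every $f\in\calP$ is even, so its restriction $f'$ to $\calX_\delta\smallsetminus\{0\}$ lies in $\mathcal E$, and
\[
 \int f\,d\mu=f(0)+\ell(f')\geq f(0)+\LP_k(f')\geq\wh f(0).
\]
Apply this to the real part of $\varphi*\widetilde\varphi$, where $\varphi\in C_c^\infty(M_{n,k})$ and $\widetilde\varphi(X)=\overline{\varphi(-X)}$. The imaginary part is odd, so we find that $\mu$ minus Lebesgue measure is a positive definite distribution. By the Bochner--Schwartz theorem, this difference is tempered and its Fourier transform is a positive measure. Thus $\mu$ is admissible, and $\wh\mu(\{0\})\geq1=\mu(\{0\})$. Theorem \ref{T:Main-1} now gives $\mu=\mu_P$, whence
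\[
 \LP_k(\Psi)=\ell(\Psi)=\int E_\Psi\,dP\geq\min_{\calL_\delta}E_\Psi .
\]

\subsection{General objectives}

Finally let $\Psi\geq0$ be even and lower semicontinuous. Choose $\Psi_j\geq0$ in $\mathcal E$ increasing to $\Psi$. The functions $E_{\Psi_j}$ are continuous on the compact space $\calL_\delta$ and increase to $E_\Psi$. Hence $E_\Psi$ attains its minimum, and
\[
 \min_{\calL_\delta}E_\Psi=\lim_j\min_{\calL_\delta}E_{\Psi_j}=\lim_j\LP_k(\Psi_j)\leq\LP_k(\Psi).
\]
This proves Theorem \ref{T:Main-2}. \qed

\end{document}
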